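\documentclass[10pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{ques}[thm]{Question}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fm}{\mathfrak{m}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\GSp}{GSp}
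\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Uni}{Uni}
\DeclareMathOperator{\dlog}{dlog}

\title{Relative crystalline representations which are not potentially Barsotti--Tate}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $K$ be a complete discretely valued field of mixed characteristic $(0,p)$, with perfect residue field and absolute ramification index $e$.
If $e<p-1$, then crystalline representations with Hodge--Tate weights $0$ and $1$ over smooth $O_K$-algebras are known to come from $p$-divisible groups.
For every $p$ and every $e\geqslant p$, we construct such a representation on a smooth $O_K$-curve which does not come from a $p$-divisible group, even up to isogeny and even after a finite cover.
It is attached to an abelian scheme on the complement of a closed point, so purity for abelian schemes fails in the same strong sense.
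The proof rests on a criterion of independent interest: for a generically ordinary abelian scheme with full symplectic monodromy, finite covers and isogenies cannot create good reduction.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Crystalline representations and $p$-divisible groups}

Tate proved in \cite{tate} that a $p$-divisible group over a noetherian normal domain of generic characteristic zero is determined by its Tate module.
One would therefore like to know which Galois representations occur in this way.
Over the ring of integers of a $p$-adic field, the answer predicted by Fontaine was established by Breuil \cite{breuil} and Kisin \cite{kisin}.
For bases of higher dimension, Brinon \cite{brinon} defined crystalline representations, and their relation to $p$-divisible groups has been studied in \cite{brinon-trihan, kim, moon, liu-moon, dlms}.

\subsubsection{The aim of this paper}

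We show that the relative form of Fontaine's prediction is false for $\Q_p$-representations as soon as the ramification index is at least $p$, and that it remains false if finite covers of the base are allowed (see Theorem \ref{intro:main}).
The previously known counterexamples concern lattices, and they disappear after an isogeny.
To formulate the problem, we first recall what is known over local fields and over smooth algebras.

\subsubsection{The case of local fields}

Let $K$ be a complete discretely valued field of characteristic $0$ with perfect residue field of characteristic $p$.
Let $O_K$ be its ring of integers and $e$ its absolute ramification index.

\begin{defi}\label{defi:BT}
Let $R$ be a noetherian normal domain whose fraction field $F$ has characteristic $0$.
A $\Q_p$-representation $V$ of $\Gal(\overline{F}/F)$ is \emph{Barsotti--Tate over $R$} if $V\simeq V_p(G)=T_p(G)[1/p]$ for a $p$-divisible group $G$ over $R$.
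It is \emph{potentially Barsotti--Tate over $R$} if, for some finite extension $F'/F$, its restriction to $\Gal(\overline{F}/F')$ is Barsotti--Tate over the normalisation of $R$ in $F'$.
\end{defi}

No condition is imposed on the ramification of $F'/F$.
Both properties are inherited along injective homomorphisms of such domains.
For $R=O_K$, a representation is Barsotti--Tate if and only if it is crystalline with Hodge--Tate weights in $\{0,1\}$, and then each of its stable lattices is the Tate module of a $p$-divisible group (see \cite[Corollary 2.2.6]{kisin}).

\subsubsection{The relative case}

Let $R$ be a \emph{small} $O_K$-algebra, i.e.\ the $p$-adic completion of an \'etale algebra over $O_K[u_1^{\pm1},\ldots,u_n^{\pm1}]$ with connected special fibre.
The rational Tate module of a $p$-divisible group over $R$ is a crystalline representation of $\pi_1(\Spec R[1/p])$ with Hodge--Tate weights in $\{0,1\}$.
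Moon asked which of these representations arise from $p$-divisible groups (see \cite[Question 1.2]{moon}, and also the introduction of \cite{liu-moon}).
The basic point to decide is the following.

\begin{ques}\label{ques}
Is every crystalline $\Q_p$-representation of $\pi_1(\Spec R[1/p])$ with Hodge--Tate weights in $\{0,1\}$ Barsotti--Tate over $R$?
Is it at least potentially Barsotti--Tate?
\end{ques}

For $e<p-1$ the answer is affirmative, even for lattices (see \cite{liu-moon, dlms}).
For arbitrary $e$, a class of representations of rank two over $O_K[[t]]$ is shown to be Barsotti--Tate in \cite{moon}.
For $e\geqslant p$, the example of Raynaud--Ogus--Gabber \cite[Section 6]{dejong-oort} and its generalisations by Vasiu--Zink \cite[Theorem 28]{vasiu-zink} give abelian schemes over the punctured spectrum of $O_K[[t]]$ which do not extend.
These are quotients of abelian schemes which do extend, so their rational Tate modules are Barsotti--Tate, and they leave Question \ref{ques} open.

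\subsection{Main results}

Our answer is obtained by combining two theorems.
Let $k$ be an algebraically closed field of characteristic $p$.
The prime $p=2$ is allowed throughout.

\subsubsection{A criterion for good reduction}

If the monodromy group of a lattice $T$ contains $\Sp(T)$, then $T$ is the only stable lattice in $T[1/p]$ up to scaling, and isogenies give nothing new.
This remark says nothing about finite covers, because every lattice in $T[1/p]$ is stable under some open subgroup.
The first theorem deals with all these lattices at once.

\begin{thm}[Theorem \ref{thm:criterion}]\label{intro:criterion}
Let $R$ be a complete regular local ring of characteristic $0$ with residue field $k$, and let $A$ be a principally polarised abelian scheme over $R[1/p]$.
Assume that $A$ has good ordinary reduction at the height one primes containing $p$, and that the image of Galois in $\mathrm{GL}(T_pA)$ contains $\Sp(T_pA)$.
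Then $V_pA$ is potentially Barsotti--Tate over $R$ if and only if $A$ extends to an abelian scheme over $R$.
\end{thm}

For the proof, we sum the degrees of the finite flat subgroups of $A[p^n]$ over a Hecke orbit.
This sum is smallest at ordinary points (see Proposition \ref{prop:average}).
If one of the corresponding quotients extends over a finite cover, then all of them do by Galois conjugation, and the kernels of the complementary isogenies yield the opposite inequality.
The resulting equality forces these kernels to be flat.

\subsubsection{Families with full monodromy}

The second theorem supplies abelian schemes to which the criterion applies.

\begin{thm}[Theorem \ref{thm:family}]\label{intro:family}
Assume that $K$ has residue field $k$ and that $e\geqslant p$.
Let $R=O_K[[t]]$ and $g\geqslant 2$.
Then there is a principally polarised abelian scheme $A$ of relative dimension $g$ over the blow-up of $\Spec R$ at its closed point, such that $A|_{R[1/p]}$ satisfies the assumptions of Theorem \ref{intro:criterion} and does not extend to $R$.
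\end{thm}

We obtain $A$ by placing Moret-Bailly's supersingular pencil on the exceptional curve and deforming it.
There is a single obstruction, which a symmetry argument shows to vanish when $e\geqslant p$.
The deformation can then be made generic along the special fibre, and this forces its monodromy to be large.

\subsubsection{The counterexample}

After an algebraisation, we arrive at a negative answer to both parts of Question \ref{ques}.

\begin{thm}[Theorem \ref{thm:main}]\label{intro:main}
Assume that $e\geqslant p$, and let $g\geqslant 2$.
Then there exist a smooth affine $O_K$-curve $Y$ whose $p$-adically completed coordinate ring $R_Y$ is small, a closed point $y$ of its special fibre, and a principally polarised abelian scheme $A$ of relative dimension $g$ over $Y\setminus\{y\}$, with the following properties:
\begin{enumerate}
\item The representation $V_pA$ of $\pi_1(\Spec R_Y[1/p])$ is crystalline with Hodge--Tate weights $0$ and $1$.
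\item It is not potentially Barsotti--Tate over $R_Y$, nor over the completed strict henselisation of $\cO_{Y,y}$.
\end{enumerate}
In particular, $A$ is not generically isogenous to an abelian scheme over any finite surjective cover of $Y$.
\end{thm}

The bound on $e$ is optimal: for $e\leqslant p-1$, every abelian scheme over $Y\setminus\{y\}$ extends to $Y$ by \cite[Corollary 5]{vasiu-zink}.
We do not describe all Barsotti--Tate representations for $e\geqslant p$; Theorem \ref{intro:criterion} does so only within the class considered there.

\subsection{Relation to earlier works}

Grothendieck proved purity for abelian schemes over regular schemes of characteristic $0$, and noted that supersingular families give counterexamples in characteristic $p$ (see \cite[Corollaire 4.5 and Remarques 4.6]{grothendieck}).
The idea of transporting a moving subgroup $\alpha_p$ to a blow-up in mixed characteristic is that of the Raynaud--Ogus--Gabber example.
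The threshold $e=p$ for extension without isogeny is due to Vasiu--Zink \cite{vasiu-zink}.
Recently, Gatine \cite{gatine} descended their examples to principally polarised ones over bases of finite type, in order to show that pointwise good reduction does not imply global good reduction.
Theorem \ref{intro:main} strengthens these results by excluding isogenies and finite covers, in the same range of $e$.

The comparison of a Hecke average with its value at ordinary points goes back to Autissier's work on average Faltings heights \cite{autissier}.
Proposition \ref{prop:average} is a local inequality of the same kind, for arbitrary Hecke orbits, expressed by means of Fargues' degree \cite{fargues}.
We prove it directly, because the case of equality in the argument is what we need.
To pass from $p$-divisible groups back to abelian schemes, we use a theorem of Krishnamoorthy--P\'al \cite{krishnamoorthy-pal}.

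\medskip
\noindent\textbf{Outline of the paper.}
Section \ref{sec:prelims} recalls the facts that we use about extensions, degrees and ordinary abelian varieties.
Theorem \ref{intro:criterion} is proved in Section \ref{sec:criterion} and Theorem \ref{intro:family} in Section \ref{sec:family}; these two sections are independent of each other.
Section \ref{sec:main} deduces Theorem \ref{intro:main}.
Appendix \ref{sec:appendix} contains two elementary lemmas.

\section{Preliminaries}\label{sec:prelims}

\subsection{Notation}

We fix an algebraically closed field $k$ of characteristic $p$ and set $W=W(k)$.
All group schemes are commutative.

A \emph{place} of a ring $Q$ is a homomorphism $s\colon Q\to O$, where $O$ is a complete discrete valuation ring of mixed characteristic $(0,p)$.
We normalise the valuation of $O$ by $v(p)=1$.
If $Q$ is local, we call $s$ \emph{local} when it is a local homomorphism.
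If $Q$ is a noetherian normal domain of characteristic $0$, its \emph{boundary places} are the maps to its completed local rings at the height one primes containing $p$.

Let $M$ be a free module of rank $2g$ over $\Z_p$ or $\Z/p^n$, with a perfect alternating pairing.
A \emph{Lagrangian} in $M$ is an isotropic direct summand of rank $g$.
The group $\Sp(M)$ acts transitively on Lagrangians, and the map $\Sp_{2g}(\Z_p)\to\Sp_{2g}(\Z/p^n)$ is surjective.

\subsection{Extension theorems}

Let $Q$ be a noetherian normal domain of characteristic $0$.

\begin{thm}[{\cite[Theorem 4]{tate}}]\label{thm:tate}
Restriction to the generic fibre is fully faithful on $p$-divisible groups over $Q$.
\end{thm}

\begin{thm}[{\cite[Section 6]{krishnamoorthy-pal}}]\label{thm:KP}
An abelian scheme over $Q[1/p]$ extends to an abelian scheme over $Q$ if and only if its $p$-divisible group extends to a $p$-divisible group over $Q$.
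\end{thm}

For discrete valuation rings, Theorem \ref{thm:KP} is Grothendieck's criterion for good reduction.
Over a noetherian normal base, homomorphisms of abelian schemes extend from dense open subsets (see \cite[Chapter I, Proposition 2.7]{faltings-chai}).
Thus an extension is unique, and it inherits any principal polarisation.

\subsection{Degrees of finite flat group schemes}

Let $O$ be a complete discrete valuation ring of mixed characteristic $(0,p)$, and let $D$ be a finite flat group scheme over $O$ of order $|D|$.
Its \emph{degree} $\deg D$ is the valuation of the Fitting ideal of the module $\omega_D$ of invariant differentials.
It has the following properties (see \cite{fargues} and \cite[Appendice]{raynaud}):
\begin{enumerate}
\item[(D1)] The degree is additive in short exact sequences and invariant under extension of $O$.
\item[(D2)] \'Etale groups have degree $0$, and multiplicative groups of order $p^j$ have degree $j$. For a $p$-divisible group $G$, we have $\deg G[p^n]=n\dim G$.
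\item[(D3)] The discriminant of the $O$-algebra $\cO(D)$ has valuation $|D|\deg D$.
\end{enumerate}

Let $\cA$ be a principally polarised abelian scheme over $O$ all of whose $p^n$-torsion points are defined over $O$.
Equip $M=\cA[p^n](O)$ with the Weil pairing.
For a subgroup $H\subset M$, write $\overline{H}\subset\cA$ for its schematic closure.
If $\cA$ has ordinary reduction, then the points of the identity component of $\cA[p^n]$ form a Lagrangian $M^0$, and (D1) and (D2) give
\begin{equation}\label{eq:ordinary}
\deg\overline{H}=\log_p|H\cap M^0|.
\end{equation}

\begin{defi}
Let $M$ be a symplectic module over $\Z/p^n$, and let $\Omega$ be an orbit of $\Sp(M)$ on the set of subgroups of $M$.
Choose a Lagrangian $M^0$, and set
\[
\delta(\Omega)=\sum_{H\in\Omega}\log_p|H\cap M^0|.
\]
By transitivity, this integer does not depend on $M^0$.
\end{defi}

\subsection{The Siegel moduli scheme}\label{subsec:siegel}

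Fix $N\geqslant 3$ prime to $p$.
Let $\cM$ be the moduli scheme over $\Z[1/N]$ of principally polarised abelian schemes of relative dimension $g$ with a level $N$ structure.
It is smooth and quasi-projective of relative dimension $d=g(g+1)/2$.
Its tangent bundle $\cT$ is the bundle of symmetric tensors in the tensor square of the Lie algebra of the universal abelian scheme.
The ordinary locus $\cM_k^{\mathrm{ord}}$ is the non-vanishing locus of the Hasse invariant, and it is dense in $\cM_k$ (see \cite{faltings-chai, norman-oort}).

Let $\mathrm{Ig}\to\cM_k^{\mathrm{ord}}$ be the finite \'etale Galois cover which trivialises the \'etale quotient of the $p$-torsion.
Over $\mathrm{Ig}$, the $p$-torsion is an extension of $(\Z/p)^g$ by $\mu_p^g$.
This gives classes $q_{ij}\in H^1_{\mathrm{fppf}}(\mathrm{Ig},\mu_p)$, and hence differential forms $\dlog q_{ij}$.
Over the completed local ring at a closed point, the $q_{ij}$ are the Serre--Tate coordinates modulo $p$-th powers (see \cite{katz}).
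Therefore $\dlog q_{ij}=\dlog q_{ji}$, and the forms with $i\leqslant j$ are a basis of $\Omega^1_{\mathrm{Ig}/k}$.
Their $\F_p$-span is stable under the Galois group, so the product
\begin{equation}\label{eq:theta}
\Theta=\prod_{0\neq\xi\in\F_p^d}\Big(\sum_{i\leqslant j}\xi_{ij}\dlog q_{ij}\Big)
\end{equation}
descends to a nowhere vanishing section of $\mathrm{Sym}^{p^d-1}\Omega^1$ on $\cM_k^{\mathrm{ord}}$.

\begin{defi}
An arc $\gamma\colon\Spec k[[t]]\to\cM_k$ over $k$ is \emph{generic} if it maps the generic point into $\cM_k^{\mathrm{ord}}$, and the pullback of $\Theta$ to $k((t))$ is non-zero.
\end{defi}

\begin{lem}\label{lem:arcs}
For every $c\geqslant 1$, each $k$-morphism $\Spec k[t]/(t^c)\to\cM_k$ extends to a generic arc.
Any arc which agrees with a given generic arc modulo a sufficiently high power of $t$ is generic.
\end{lem}
\begin{proof}
Choose \'etale coordinates $z_1,\ldots,z_d$ vanishing at the image of the closed point, and let $\mathrm{Ha}\neq0$ be a local equation of the Hasse invariant.
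For $r$ large, we have $\mathrm{Ha}^r\,\Theta=P(z,dz)$, where $P\in k[[z_1,\ldots,z_d]][w_1,\ldots,w_d]$ is non-zero and divisible by $\mathrm{Ha}$.
An arc $z(t)\in(tk[[t]])^d$ is generic if and only if $P(z(t),z'(t))\neq0$.
This condition is open for the $t$-adic topology.
By Lemma \ref{lem:series}, it can be met with $z(t)$ prescribed modulo $t^c$.
\end{proof}

\section{Hecke averages and good reduction}\label{sec:criterion}

This section is devoted to the following criterion.

\begin{thm}\label{thm:criterion}
Let $R$ be a complete regular local ring with residue field $k$ and fraction field $F$ of characteristic $0$.
Let $A$ be a principally polarised abelian scheme of relative dimension $g$ over $R[1/p]$, such that:
\begin{enumerate}
\item $A$ has good ordinary reduction at each height one prime of $R$ containing $p$;
\item the image of $\Gal(\overline{F}/F)$ in $\mathrm{GL}(T_pA)$ contains $\Sp(T_pA)$.
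\end{enumerate}
Then $V_pA$ is potentially Barsotti--Tate over $R$ if and only if $A$ extends to an abelian scheme over $R$.
\end{thm}

We first study how degrees vary with the place.

\subsection{A minimum principle for degrees}

Let $Q$ be a noetherian normal local domain of characteristic $0$ and residue characteristic $p$.
Let $D$ be a finite flat group scheme over $Q$, and let $H\subset D(Q)$ be a subgroup of order $h$.
Since $D$ is \'etale over $Q[1/p]$, the sections in $H$ are pairwise disjoint over $Q[1/p]$.
For a place $s\colon Q\to O$, the schematic closure of $H$ in $s^*D$ is thus a finite flat subgroup of order $h$, which we denote by $\overline{H}_s$.

\begin{lem}\label{lem:minimum}
Let $D_1,\ldots,D_r$ be finite flat group schemes over $Q$, and let $H_i\subset D_i(Q)$ be subgroups of the same order $h$.
For a place $s$, set $\Phi(s)=\sum_i\deg\overline{H}_{i,s}$.
Assume that $\Phi$ takes the same integer value $c$ at all boundary places.
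Then:
\begin{enumerate}
\item We have $\Phi(s)\geqslant c$ for every place $s$.
\item If $\Phi(s)=c$ for one local place $s$, then the schematic closure of each $H_i$ in $D_i$ is a finite flat subgroup scheme over $Q$.
\end{enumerate}
\end{lem}
\begin{proof}
Evaluation at the points of $H_i$ is a map of finite free $Q$-modules $\mathrm{ev}_i\colon\cO(D_i)\to Q^{H_i}$.
Let $\fa_i\subset Q$ be the ideal generated by its $h\times h$ minors.
After base change along a place $s\colon Q\to O$, the image of $\mathrm{ev}_i$ is the order $\cO(\overline{H}_{i,s})\subset O^{H_i}$.
Its index is $s(\fa_i)O$, so its discriminant is $s(\fa_i)^2O$.
Set $\fa=\prod_i\fa_i^2$.
By (D3), we obtain
\begin{equation}\label{eq:minors}
v(s(\fa)O)=h\,\Phi(s).
\end{equation}
Applied to the boundary places, this shows that the elements of $p^{-hc}\fa\subset Q[1/p]$ are regular at all height one primes.
As $Q$ is normal, $\mathfrak{b}=p^{-hc}\fa$ is an ideal of $Q$.
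Now (1) follows from \eqref{eq:minors}.

In the situation of (2), we have $s(\mathfrak{b})O=O$ for a local $s$, and so $\mathfrak{b}=Q$.
Hence each $\fa_i$ is invertible.
Since $Q$ is local, $\fa_i$ is generated by one of the minors.
By Cramer's rule, the corresponding $h$ columns are a basis of the image of $\mathrm{ev}_i$.
This image is the coordinate ring of the schematic closure of $H_i$.
So the closure is flat, and therefore it is a subgroup scheme.
\end{proof}

Applying the first part of the lemma to a universal deformation gives the inequality announced in the introduction.

\begin{prop}\label{prop:average}
Let $O$ be the ring of integers of a finite extension of $W[1/p]$.
Let $\cA$ be a principally polarised abelian scheme over $O$ all of whose $p^n$-torsion points are defined over $O$.
Then, for every orbit $\Omega$ of the symplectic group on the subgroups of $\cA[p^n](O)$, we have
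\[
\sum_{H\in\Omega}\deg\overline{H}\geqslant\delta(\Omega).
\]
\end{prop}
\begin{proof}
Choose a level $N$ structure on $\cA$.
Then $\cA$ is the pullback of the universal abelian scheme along a map $Q_0\to O$, where $Q_0\simeq W[[z_1,\ldots,z_d]]$ is a completed local ring of $\cM_W$.
Let $Q$ be the normalisation of $Q_0$ in the field generated by the $p^n$-torsion points, and let $D$ be the $p^n$-torsion of the universal abelian scheme over $Q$.
The ring $Q$ is a normal local domain, finite over $Q_0$.
After enlarging $O$, the map $Q_0\to O$ extends to a place $s$ of $Q$.

The group $D$ is constant over $Q[1/p]$.
So each place identifies $D(Q)$ with the $p^n$-torsion of the corresponding abelian variety, compatibly with the Weil pairings.
Using $s$, we regard $\Omega$ as an orbit of subgroups of $D(Q)$.
Every boundary place of $Q$ lies above the prime $pQ_0$, at which the universal abelian scheme is ordinary, by density of the ordinary locus.
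By \eqref{eq:ordinary}, the sum of the degrees over $\Omega$ equals $\delta(\Omega)$ at each boundary place.
Lemma \ref{lem:minimum} (1) now gives the inequality.
\end{proof}

\subsection{Removing the isogeny}

\begin{proof}[Proof of Theorem \ref{thm:criterion}]
If $A$ extends, then $V_pA$ is Barsotti--Tate.
Conversely, assume that $V_pA$ is potentially Barsotti--Tate.
Then there are a finite extension $F'/F$, an integer $n\geqslant1$ and a $\Gal(\overline{F}/F')$-stable subgroup $H_1\subset M=A[p^n](\overline{F})$, such that $A[p^\infty]_{F'}/H_1$ extends to a $p$-divisible group $G_1$ over the normalisation $R'$ of $R$ in $F'$.
We enlarge $F'$ so that it is Galois over $F$ and all points of $M$ are $F'$-rational.
The ring $R'$ is a complete normal local domain with residue field $k$.

Let $\Omega=\{H_1,\ldots,H_r\}$ be the $\Sp(M)$-orbit of $H_1$.
By assumption (2), we have $H_i=\sigma_i(H_1)$ for some $\sigma_i\in\Gal(F'/F)$.
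Therefore $G_i=G_1\otimes_{R',\sigma_i}R'$ is a $p$-divisible group over $R'$ with generic fibre $A[p^\infty]/H_i$.
This identification extends over the normal ring $R'[1/p]$, where both groups are \'etale.
Set
\[
J_i=M/H_i\subset G_i[p^n](F')=G_i[p^n](R').
\]
Over $R'[1/p]$, multiplication by $p^n$ induces an isomorphism $G_i/J_i\simeq A[p^\infty]$.

Let $s\colon R'\to O$ be a place.
The quotient $s^*G_1/\overline{J}_{1,s}$ extends the $p$-divisible group of $s^*A$.
So $s^*A$ extends to a principally polarised abelian scheme $\cA_s$ over $O$, by Theorem \ref{thm:KP}.
Let $\overline{H}_{i,s}$ be the closure of $H_i$ in $\cA_s$.
Theorem \ref{thm:tate} identifies $s^*G_i$ with $\cA_s[p^\infty]/\overline{H}_{i,s}$, and hence $\overline{J}_{i,s}$ with $\cA_s[p^n]/\overline{H}_{i,s}$.
By (D1) and (D2), we get
\begin{equation}\label{eq:complement}
\Phi(s):=\sum_{i=1}^r\deg\overline{J}_{i,s}=rng-\sum_{i=1}^r\deg\overline{H}_{i,s}.
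\end{equation}
Set $c=rng-\delta(\Omega)$.
If $s$ is a boundary place, then $\cA_s$ is ordinary by assumption (1), so $\Phi(s)=c$ by \eqref{eq:ordinary}.
Thus Lemma \ref{lem:minimum} applies to the subgroups $J_i\subset G_i[p^n](R')$.

Choose a prime $\mathfrak{q}\subset R'$ with $p\notin\mathfrak{q}$ and $\dim R'/\mathfrak{q}=1$.
The normalisation $O$ of $R'/\mathfrak{q}$ is finite over $W$, and it defines a local place $s$.
Lemma \ref{lem:minimum} (1) gives $\Phi(s)\geqslant c$.
On the other hand, Proposition \ref{prop:average} and \eqref{eq:complement} give $\Phi(s)\leqslant c$.
By Lemma \ref{lem:minimum} (2), the closure of $J_1$ in $G_1[p^n]$ is therefore a finite flat subgroup over $R'$.
The quotient of $G_1$ by this subgroup is a $p$-divisible group over $R'$ which extends $A[p^\infty]$.
By Theorem \ref{thm:KP}, the abelian scheme $A_{R'[1/p]}$ extends to $R'$.

It remains to descend to $R$.
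By assumption (1), the finite \'etale $R[1/p]$-scheme $A[N]$ is unramified at the height one primes containing $p$.
Since $R$ is regular and strictly henselian, $A[N]$ is constant by Zariski--Nagata purity.
So $A$ is classified by a map $\Spec R[1/p]\to\cM$, whose pullback to $R'[1/p]$ extends to $\Spec R'$.
As $R'$ is local, this extension factors through an affine open subscheme $\Spec B\subset\cM$.
The image of $B$ lies in $R'\cap F=R$, and hence $A$ extends to $R$.
\end{proof}

\section{Deformations of a supersingular pencil}\label{sec:family}

In this section, $K$ is a finite extension of $W[1/p]$ with $e\geqslant p$, and $\pi$ is a uniformiser of $K$.
We fix $g\geqslant2$.
Set $R=O_K[[t]]$, $\fm=(\pi,t)$ and $U=\Spec R\setminus\{\fm\}$.
Let $X$ be the blow-up of $\Spec R$ at $\fm$; it is a regular scheme of dimension two which contains $U$.

\begin{thm}\label{thm:family}
There is a principally polarised abelian scheme $A$ of relative dimension $g$ over $X$ such that:
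\begin{enumerate}
\item $A$ is ordinary at the point $\pi R$ of $U$;
\item the image of $\pi_1(\Spec R[1/p])$ in $\mathrm{GL}(T_pA)$ contains $\Sp(T_pA)$;
\item $A|_{R[1/p]}$ does not extend to an abelian scheme over $R$.
\end{enumerate}
\end{thm}

The theorem is the conjunction of Propositions \ref{prop:existence} and \ref{prop:monodromy} below.
We need some more notation.
Let $E\subset X$ be the exceptional curve, let $I=\fm\cO_X=\cO_X(-E)$, and let $X_n$ be the closed subscheme defined by $I^n$.
The sections $x=\pi$ and $y=t$ of $I$ define a morphism
\[
\rho=(x:y)\colon X\longrightarrow\PP^1_W,\qquad\rho^*\cO(1)=I,
\]
which identifies $E$ with $\PP^1_k$.
Let $C\simeq\Spec k[[t]]$ be the strict transform of $\{\pi=0\}$.
It meets $E$ transversally at the point $\infty=(0:1)$, and $\rho|_C$ is constant with value $\infty$.
We have $C\cap X_n=\Spec k[t]/(t^n)$.

Since $e\geqslant p$, we may write $p=\varepsilon\pi^p$ with $\varepsilon\in O_K$.
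In particular, $\rho$ maps $X_p$ to $\PP^1_k$ and $X_{2p}$ to $\PP^1_{W_2}$, where $W_2=W/p^2$.

\subsection{The Moret-Bailly pencil}

Let $\Sigma$ be a supersingular elliptic curve over $k$.
The Frobenius kernel of $\Sigma^2$ is $\alpha_p\times\alpha_p$.
Let $\cH\subset\Sigma^2\times\PP^1_k$ be its subgroup of order $p$ whose Lie algebra is the tautological subbundle $\cO(-1)\subset\cO^2$.
The quotient by $\cH$ carries a principal polarisation (see \cite{moret-bailly}, and \cite{li-oort} for a treatment in all characteristics).
Set
\[
\cB=\big((\Sigma^2\times\PP^1_k)/\cH\big)\times\Sigma^{g-2}.
\]
As $\PP^1_k$ is simply connected, $\cB$ admits a level $N$ structure, and we obtain a morphism $b\colon\PP^1_k\to\cM$.
The fibre $\cB_\infty$ is a product of supersingular elliptic curves, so the $p$-operation on its Lie algebra is zero.

The group $\cH$ is the kernel of the Frobenius map of vector groups $\cO(-1)\to\cO(-p)$.
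Hence there is an exact sequence $0\to\cO(-1)\to\cO^g\to\Lie\cB\to\cO(-p)\to0$, which gives
\begin{equation}\label{eq:lie}
\Lie\cB\simeq\cO(1)\oplus\cO^{g-2}\oplus\cO(-p).
\end{equation}
It follows that $b^*\cT$ is the direct sum of $\cO(-2p)$ and of line bundles of degree at least $-p$.

The local extensions of $b$ to $\PP^1_{W_2}$ form a torsor under $b^*\cT$.
Let $o\in H^1(\PP^1_k,b^*\cT)$ be its class.

\begin{lem}\label{lem:obstruction}
We have $x^p\cdot o=0$ in $H^1(\PP^1_k,b^*\cT\otimes\cO(p))$.
\end{lem}
\begin{proof}
Only the summand $\cO(-2p)$ of $b^*\cT$ contributes to this group.
Let $o'\in H^1(\PP^1_k,\cO(-2p))$ be the corresponding component of $o$.

Set $G=\cB[p^\infty]$.
The local liftings of $G$ to $\PP^1_{W_2}$ form a torsor under $\Lie G\otimes\Lie G^\vee$, functorially in $G$ and in the thickening (see \cite[Section 4]{illusie}).
By the Serre--Tate theorem, its class $o_G$ is the image of $o$ under the inclusion of $b^*\cT$ in $\Lie G\otimes\Lie G^\vee$.
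By \eqref{eq:lie}, the latter bundle has a canonical quotient isomorphic to $\cO(-2p)$, namely its quotient of smallest slope.
The image of $o_G$ in the cohomology of this quotient is $o'$.

Embed $W(\F_{p^2})$ in the endomorphism ring of $\Sigma[p^\infty]$.
The group $\Delta=\SL_2(W(\F_{p^2}))$ then acts on $\Sigma[p^\infty]^2$, and it acts on the Lie algebra $k^2$ through $\SL_2(\F_{p^2})$.
The induced action on $\PP^1_k$ lifts to $\PP^1_{W_2}$, and $G$ is $\Delta$-equivariant.
Therefore $o_G$ and $o'$ are $\Delta$-invariant.
The group $\Delta$ is generated by elementary matrices, and these are commutators because $|\F_{p^2}|\geqslant4$.
So $\Delta$ has no non-trivial character, and the linearisation of $\cO(-2p)$ obtained from $G$ is the standard one.

The space $H^1(\PP^1_k,\cO(-2p))$ has the \v{C}ech basis $x^{-i}y^{-j}$, with $i,j\geqslant1$ and $i+j=2p$.
For $a\in\F_{p^2}^\times$, the element $\mathrm{diag}(a,a^{-1})$ multiplies $x^{-i}y^{-j}$ by $a^{\pm(i-j)}$.
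Since $|i-j|\leqslant2p-2<p^2-1$, the invariant class $o'$ is a multiple of $x^{-p}y^{-p}$.
Finally, the class $x^p\cdot x^{-p}y^{-p}=y^{-p}$ is zero in $H^1(\PP^1_k,\cO(-p))$.
\end{proof}

\subsection{Admissible morphisms}

\begin{defi}\label{defi:admissible}
A morphism $f\colon X\to\cM$ is \emph{admissible} if $f|_{X_p}=b\circ\rho|_{X_p}$ and the arc $f|_C$ is generic.
\end{defi}

\begin{prop}\label{prop:existence}
There exists an admissible morphism.
\end{prop}
\begin{proof}
Set $f_p=b\circ\rho|_{X_p}$.
The ideal of $X_p$ in $X_{2p}$ has square zero, and it equals $I^p/I^{2p}=\rho^*\cO(p)|_{X_p}$.
The map $\rho$ is a morphism from the thickening $X_p\subset X_{2p}$ to the thickening $\PP^1_k\subset\PP^1_{W_2}$.
On ideals, it sends the generator $p$ to $\varepsilon\pi^p=\varepsilon\rho^*(x^p)$.
By functoriality, the obstruction to extending $f_p$ to $X_{2p}$ is $\varepsilon\rho^*(x^p\cdot o)$, which vanishes by Lemma \ref{lem:obstruction}.
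Choose an extension $f_{2p}\colon X_{2p}\to\cM$.
By Lemma \ref{lem:arcs}, its restriction to $C\cap X_{2p}$ extends to a generic arc $\gamma\colon C\to\cM_k$.

Let $n\geqslant2p$, and suppose that we have an extension $f_n\colon X_n\to\cM$ which agrees with $\gamma$ on $C\cap X_n$.
The local extensions of $f_n$ to $X_{n+1}$ form a torsor under
\[
b^*\cT\otimes I^n/I^{n+1}=b^*\cT\otimes\cO(n).
\]
This is a sum of line bundles of non-negative degree on $E$.
Its $H^1$ vanishes, so an extension $f_{n+1}$ exists.
On $C\cap X_{n+1}$, the morphisms $f_{n+1}$ and $\gamma$ differ by an element of the fibre of this bundle at $\infty$.
As the bundle is globally generated, we may modify $f_{n+1}$ so that they agree.

Since $X$ is projective over the complete ring $R$, the compatible system $(f_n)$ comes from a morphism $f\colon X\to\cM$ (see \cite[Th\'eor\`eme 5.4.1]{ega3}).
It extends $f_p$ and restricts to $\gamma$ on $C$.
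\end{proof}

\subsection{Monodromy}

Let $f$ be any admissible morphism, and let $A$ be the corresponding abelian scheme over $X$.
The first condition in Definition \ref{defi:admissible} has the following consequence.

\begin{lem}\label{lem:nomu}
The abelian scheme $A|_U$ has no closed subgroup scheme isomorphic to $\mu_p$.
\end{lem}
\begin{proof}
Suppose that it has one.
Its schematic closure in $A[p]$ is finite flat outside finitely many closed points of $E$.
On a regular scheme of dimension two, vector bundles and their homomorphisms extend uniquely across closed points.
We thus obtain a finite flat group scheme $H$ of order $p$ over $X$ with $H|_U\simeq\mu_p$, and a homomorphism $H\to A$ which is a closed immersion at all points of codimension one.

By the classification of Tate--Oort \cite{tate-oort}, there are a line bundle $\cL$ on $X$ and a map $a\colon\cL^{-p}\to\cL^{-1}$, both functorial in $H$, such that $\omega_H$ is the cokernel of $a$.
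The group $H$ is not \'etale at the generic point of $C$, where it is $\mu_p$, nor at the generic point of $E$, where $A$ is supersingular.
So $a$ vanishes on both curves, and we have $\Lie(H|_C)=\cL|_C$ and $\Lie(H|_E)=\cL|_E$.

As $\mu_p$ is defined over $\Z_p$, the isomorphism $H|_U\simeq\mu_p$ gives a generator $\ell$ of $\cL|_U$ whose value at the generic point of $C$ satisfies $\ell^{[p]}=\ell$.
Write $\mathrm{div}(\ell)=-mE$ with $m\in\Z$.
Then $\cL|_E\simeq\cO(m)$.
The map $\cL|_E\to\Lie\cB$ is non-zero, so \eqref{eq:lie} gives $m\leqslant1$.

Let $u\in\Lie(A|_C)[1/t]$ be the image of $\ell$.
It is non-zero and satisfies $u^{[p]}=u$.
Write $u=t^{-j}u_0$, where $u_0\in\Lie(A|_C)$ is not divisible by $t$.
Since $C$ is transversal to $E$, we have $j\leqslant m\leqslant1$.
Now $A|_C$ is constant modulo $t^p$, with value $\cB_\infty$, because $f$ is admissible.
Hence the $p$-operation on $\Lie(A|_C)$ vanishes modulo $t^p$, and
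\[
u_0=t^{j}u^{[p]}=t^{-(p-1)j}u_0^{[p]}\in t^{\,p-(p-1)j}\Lie(A|_C).
\]
As $p-(p-1)j\geqslant1$, this contradicts the choice of $u_0$.
\end{proof}

\begin{prop}\label{prop:monodromy}
The abelian scheme $A$ has the three properties of Theorem \ref{thm:family}.
\end{prop}
\begin{proof}
The point $\pi R$ is the generic point of $C$, so (1) holds because $f|_C$ is generic.
If $A|_{R[1/p]}$ extended to $R$, then the pullback of the extension to $X$ would be isomorphic to $A$.
The bundle $\Lie A$ would then be trivial on $E$, contrary to \eqref{eq:lie}.
This proves (3).

For (2), set $T=T_pA$ and let $\Gamma\subset\GSp(T)$ be the image of $\pi_1(\Spec R[1/p])$.
Let $\Lambda$ be a strict henselisation of $R_{(\pi)}$, with fraction field $L$ and residue field $\kappa=k((t))^{\mathrm{sep}}$.
The multiplicative part of $A[p^\infty]$ over $\Lambda$ defines a Lagrangian $T^0\subset T$.
We check the two assumptions of Lemma \ref{lem:group}.

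Set $L_\infty=L(\mu_{p^\infty})$.
The group $\Gal(\overline{L}/L_\infty)$ acts through the subgroup $\Uni(T^0)\subset\Sp(T)$ of elements which fix $T^0$ pointwise.
This subgroup is the additive group of symmetric $g\times g$ matrices over $\Z_p$.
Modulo $p$, the entries of the action are the Kummer characters of the extension classes $q_{ij}\in\Lambda^\times/\Lambda^{\times p}$ of $A[p]$.
Suppose that the image is a proper subgroup of $\Uni(T^0)$.
Being closed, it is then also proper modulo $p$.
So there is a non-zero $\xi\in\F_p^d$ such that $\prod_{i\leqslant j}q_{ij}^{\xi_{ij}}$ is a $p$-th power in $L_\infty$.
The extensions $K(\mu_{p^n})/K$ are totally ramified and $\pi$ is a uniformiser of $\Lambda$, so $L_\infty$ has residue field $\kappa$.
The reduction of the product is therefore a $p$-th power in $\kappa$.
Thus one of the factors in \eqref{eq:theta} pulls back to zero in $\Omega^1_{\kappa/k}$, which contradicts the genericity of $f|_C$.
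We conclude that $\Gamma$ contains $\Uni(T^0)$.

Next, let $Z\subset T^0/pT^0$ be a $\Gamma$-stable subspace of $T/pT$.
It defines a subgroup scheme of $A[p]$ over $R[1/p]$.
Its closure $D$ in $A[p]|_U$ is finite flat, since $U$ is regular of dimension one.
Over $\Lambda$, the group $D$ lies in the multiplicative part of $A[p]$.
So its Cartier dual is \'etale over $U$, and hence constant by Zariski--Nagata purity.
Thus $D\simeq\mu_p^{\dim Z}$, and Lemma \ref{lem:nomu} gives $Z=0$.
Now Lemma \ref{lem:group} shows that $\Gamma$ contains $\Sp(T)$.
\end{proof}

\section{The counterexample on a smooth curve}\label{sec:main}

We return to a complete discretely valued field $K$ of characteristic $0$ with an arbitrary perfect residue field of characteristic $p$.
Let $\pi$ be a uniformiser of $K$, and let $k$ be an algebraic closure of its residue field.

\begin{thm}\label{thm:main}
Assume that $e\geqslant p$, and let $g\geqslant2$.
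Then there exist a connected affine \'etale scheme $Y$ over $\mathbb{G}_{m,O_K}$ with connected special fibre, a closed point $y$ of the special fibre, and a principally polarised abelian scheme $A$ of relative dimension $g$ over the blow-up of $Y$ at $y$, with the following properties.
Let $R_Y$ be the $p$-adic completion of $\cO(Y)$, and let $R$ be the completed strict henselisation of $\cO_{Y,y}$.
\begin{enumerate}
\item The representation $V_pA$ of $\pi_1(\Spec R_Y[1/p])$ is crystalline with Hodge--Tate weights $0$ and $1$.
\item It is not potentially Barsotti--Tate over any of the rings $\cO_{Y,y}$, $R_Y$ and $R$.
\end{enumerate}
\end{thm}
\begin{proof}
Let $O^{\mathrm{ur}}$ be the strict henselisation of $O_K$; it is an excellent discrete valuation ring.
Let $R^h$ be the henselisation of $O^{\mathrm{ur}}[t]$ at $(\pi,t)$, and let $X^h$ be the blow-up of $\Spec R^h$ at its closed point.
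The completion of $R^h$ is $R=O_{\breve K}[[t]]$, where $\breve K$ is the completed maximal unramified extension of $K$.
So Section \ref{sec:family} applies to $X=X^h\otimes_{R^h}R$, and Proposition \ref{prop:existence} gives an admissible morphism $f\colon X\to\cM$.

The functor $B\mapsto\mathrm{Hom}(X^h\otimes_{R^h}B,\cM)$ on $R^h$-algebras commutes with filtered colimits.
By Artin's approximation theorem \cite[Theorem 1.12]{artin}, for any $c$ there is a morphism $f^h\colon X^h\to\cM$ which agrees with $f$ on $X_c$.
If $c\geqslant p$ is large enough, then the base change of $f^h$ to $X$ is again admissible, by Lemma \ref{lem:arcs}.

The ring $R^h$ is a filtered colimit of \'etale algebras over $O_K[t,(1+t)^{-1}]$.
So $f^h$ is defined over the blow-up of the ideal $(\pi,t)$ in the spectrum $Y$ of one of them.
Let $y\in Y$ be the image of the closed point of $\Spec R^h$.
We shrink $Y$ so that it is connected, its special fibre is connected, and $y$ is the only zero of $(\pi,t)$.
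Then $R$ is the completed strict henselisation of $\cO_{Y,y}$.
Let $A$ be the resulting abelian scheme over the blow-up.

By Proposition \ref{prop:monodromy}, the pullback of $A$ to $R[1/p]$ satisfies the assumptions of Theorem \ref{thm:criterion} and does not extend to $R$.
Hence $V_pA$ is not potentially Barsotti--Tate over $R$.
The normal domains $\cO_{Y,y}$ and $R_Y$ embed into $R$, so (2) follows.

For (1), a classical point of the rigid generic fibre of $\mathrm{Spf}\,R_Y$ is given by an $O_{K'}$-point of $Y$, where $K'/K$ is finite.
It lifts to the blow-up by properness.
So the fibre of $A$ at this point has good reduction, and its rational Tate module is crystalline with Hodge--Tate weights $0$ and $1$.
By the theorem of Guo--Yang \cite{guo-yang}, a $\Z_p$-local system on the generic fibre of a smooth formal $O_K$-scheme is crystalline if it is crystalline at all classical points.
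Its Hodge--Tate weights can then be read off at any such point, which proves (1).
\end{proof}

\appendix
\section{Two elementary lemmas}\label{sec:appendix}

\subsection{Power series}

\begin{lem}\label{lem:series}
Let $P\in k[[z_1,\ldots,z_d]][w_1,\ldots,w_d]$ be non-zero, let $z^0\in(tk[[t]])^d$, and let $c\geqslant1$.
Then there is $z(t)\equiv z^0\bmod t^c$ such that $P(z(t),z'(t))\neq0$.
\end{lem}
\begin{proof}
Write $P=\sum_\alpha P_\alpha(w)z^\alpha$, and choose $\alpha$ such that the polynomial $P_\alpha$ is non-zero.
For each $i$, the derivatives of the elements of $z_i^0+t^ck[[t]]$ form an infinite set.
So there is $z^1\equiv z^0\bmod t^c$ with $P_\alpha((z^1)')\neq0$.
Then $P^1(z)=P(z,(z^1)')$ is a non-zero element of $k[[t]][[z_1,\ldots,z_d]]$.

All elements of the infinite set $S_i=z_i^1+t^{pc}k[[t^p]]$ have the same derivative as $z_i^1$.
By Weierstrass preparation, a non-zero power series in one variable over $k[[t]]$ has finitely many zeros in $tk[[t]]$.
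By induction on $d$, the series $P^1$ does not vanish identically on $S_1\times\cdots\times S_d$.
Any point where it does not vanish has the required properties.
\end{proof}

\subsection{Subgroups of the symplectic group}

Let $T$ be a symplectic $\Z_p$-module of rank $2g$.
For a Lagrangian $T^0$, let $\Uni(T^0)\subset\Sp(T)$ be the subgroup which fixes $T^0$ pointwise.
A bar denotes reduction modulo $p$.

\begin{lem}\label{lem:group}
Let $\Gamma\subset\GSp(T)$ be a closed subgroup.
Assume that $\Gamma$ contains $\Uni(T^0)$, and that no non-zero subspace of $\overline{T}{}^0$ is $\Gamma$-stable.
Then $\Gamma$ contains $\Sp(T)$.
\end{lem}
\begin{proof}
By conjugation, $\Gamma$ contains $\Uni(\gamma T^0)$ for all $\gamma\in\Gamma$.
The intersection of the Lagrangians $\gamma\overline{T}{}^0$ is $\Gamma$-stable, and hence zero.
Taking orthogonal complements, we see that they span $\overline{T}$.

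Choose $T^1$ in the $\Gamma$-orbit of $T^0$ such that $Z=\overline{T}{}^0\cap\overline{T}{}^1$ has minimal dimension, and suppose that $Z\neq0$.
Then $Z^\perp=\overline{T}{}^0+\overline{T}{}^1$ is a proper subspace.
So there are $\gamma\in\Gamma$ and $w\in\gamma T^0$ with $\overline{w}\notin Z^\perp$.
The transvection $\tau(u)=u+\langle u,w\rangle w$ lies in $\Uni(\gamma T^0)\subset\Gamma$.
If $u\in\overline{T}{}^1$ and $\tau(u)\in\overline{T}{}^0$, then $\langle u,\overline{w}\rangle\overline{w}\in Z^\perp$, so $\langle u,\overline{w}\rangle=0$ and $\tau(u)=u\in Z$.
Thus $\overline{T}{}^0\cap\tau\overline{T}{}^1=Z\cap\overline{w}^\perp$ is strictly smaller than $Z$, a contradiction.

Therefore $T=T^0\oplus T^1$.
In a symplectic basis adapted to this decomposition, $\Gamma$ contains the matrices $\left(\begin{smallmatrix}1&S\\0&1\end{smallmatrix}\right)$ and $\left(\begin{smallmatrix}1&0\\S&1\end{smallmatrix}\right)$ for all symmetric $S$.
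Those with entries in $\Z$ generate $\Sp_{2g}(\Z)$, which is dense in $\Sp_{2g}(\Z_p)$.
\end{proof}

\end{document}
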